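\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newdefinition{definition}{Definition}
\newdefinition{example}{Example}
\newdefinition{observation}{Observation}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\cov}{\mathtt{cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}

\begin{document}

\begin{frontmatter}

\title{Smallest String Attractors: \texorpdfstring{\\}{} Relaxation, Chains, and Constant-Factor Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A string attractor is a set of text positions such that every substring has an occurrence containing one of them. The size $\gamma$ of the smallest attractor is a central measure of repetitiveness. It is NP-hard to approximate within some constant larger than $1$, while the best known polynomial-time algorithms guarantee only a logarithmic ratio. In this paper, we give a deterministic polynomial-time algorithm that finds an attractor of size $O(\gamma)$ for every string, over any alphabet.

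First, we define a partial order in which a single text position serves a whole chain, as with the suffix chains that characterize smallest suffixient sets. Secondly, we bound the width of this order by the value $\gamma^*$ of the linear programming relaxation of the attractor problem. It follows that $\gamma=\Theta(\gamma^*)$, so $\gamma$ is asymptotically equal to a measure computable in polynomial time.
\end{abstract}

\end{frontmatter}

\section{Introduction}

Genome collections and versioned documents contain far less information than their length suggests, because most of their content is repeated. Many measures have been devised to quantify this repetitiveness and to express the space of compressed indexes~\cite{Nav21}. Kempa and Prezza~\cite{KP18} showed that the main dictionary compressors can all be seen as heuristics for one problem: finding a small set of positions, called a \emph{string attractor}, that touches some occurrence of every substring. Any attractor can be turned into a structure for random access~\cite{KP18} or pattern matching~\cite{NP19}, whose space grows with the size of the attractor. The size $\gamma$ of the smallest attractor has since become a standard point of comparison for other measures.

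The main drawback of $\gamma$ is that it is hard to compute. Kempa and Prezza~\cite{KP18} studied $k$-attractors, which need to cover only the substrings of length up to $k$; on strings of length $n$, attractors are the case $k=n$. They proved that, for every $k\ge3$, it is NP-hard to approximate the smallest $k$-attractor within any constant below $11809/11808$. They also gave an $O(\log k)$-approximation through set cover. For constant $k$ the best ratio is thus a constant, and later work refined this case~\cite{KPPR18,FW24}. For $\gamma$ itself, the gap between a constant and $O(\log n)$ has remained open.

The usual measures do not close this gap. The Lempel-Ziv parse yields an attractor of size $O(\gamma\log(n/\gamma))$~\cite{KP18,KNP23}, but on Thue-Morse words even the smallest bidirectional macro scheme is $\Omega(\log n)$ times larger than $\gamma$~\cite{BFIKMN21}. The substring complexity $\delta$ is an easily computed lower bound, but it can be $\Omega(\log n)$ times smaller than $\gamma$~\cite{KNP23}. Exact methods based on MAX-SAT~\cite{BGIKKN22} have no polynomial time guarantee. Constant-factor approximations are also unknown for the smallest grammar and the smallest macro scheme~\cite{SB26}.

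There is, however, a one-sided relative of attractors that can be minimized exactly. A \emph{suffixient set}~\cite{DGLMP23,COP24} must contain the ending position of an occurrence of each right-extension, that is, of each substring $xa$ such that $x$ is also followed somewhere by a symbol other than $a$. Fujimaru, Navarro, Romana, and Urbina~\cite{FNRU25} study its minimum size $\chi$ by arranging the right-extensions into \emph{suffix chains}. One position serves a whole chain, and the number of chains needed is the number of supermaximal extensions. They also show that $\chi=\Theta(n)$ on de Bruijn sequences, where $\gamma=O(n/\log n)$, so $\chi$ is not a good approximation of $\gamma$ either.

In this paper we show that a different chain decomposition does lead to a good approximation, once the objects to be chained are chosen with the help of a linear program. Let $\gamma^*\le\gamma$ be the optimum of the natural relaxation of the attractor problem (Definition~\ref{def:frac}).

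\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given a string over any alphabet, returns an attractor of size $O(\gamma^*)$. Hence $\gamma=\Theta(\gamma^*)$, and the smallest attractor can be approximated within an absolute constant factor.
\end{theorem}

By the hardness result above, only the value of the constant can be improved, unless $\mathrm{P}=\mathrm{NP}$. Our constant is very large, and we make no attempt to optimize it.

The algorithm works in rounds. Each round covers only the substrings whose fractional weight is close to $1$. All the others have some slack, so the fractional solution can then be scaled down, and the costs of the rounds form a geometric series. Within a round, we replace the substrings to be covered by a partially ordered set of \emph{demands}, and we spend one position per chain (Section~\ref{sec:demands}). The core of the proof is that this order has width $O(\gamma^*)$ (Section~\ref{sec:width}). What separates the problem from general set cover is that, if two uncovered substrings overlap in the text, their union is also uncovered, and so it must carry fractional weight too.

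We borrow two ideas. Our processing order is built from minimizers~\cite{SWA03,RHHMY04}, with periodic blocks set aside as in string synchronizing sets~\cite{KK19}. Reducing a covering problem on pairs of sets to Dilworth's theorem is in the spirit of Frank and Jord\'an~\cite{FJ95}, although our families lack the closure under intersection that their theorem needs.

\section{Preliminaries}

We fix a string $w$ of length $n\ge1$. All substrings are nonempty. We write $[i,j]$, $(i,j]$, and $[i,j)$ for intervals of integers, and $I+d$ for the set $I$ shifted by $d$. An interval $[i,j]\subseteq[1,n]$ is an \emph{occurrence} of the substring $w[i]\cdots w[j]$. We apply to an interval any term defined for the substring it spells. Two intervals \emph{overlap} if they share a position. A substring is \emph{isolated} if no two distinct occurrences of it overlap.

A string $x$ has \emph{period} $\pi\ge1$ if $x[i]=x[i+\pi]$ whenever both symbols exist. By the theorem of Fine and Wilf~\cite{FW65}, a string with periods $\pi$ and $\pi'$ and length at least $\pi+\pi'-1$ also has period $\gcd(\pi,\pi')$. We use it in the following form.

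\begin{lemma}\label{le:period}
If two intervals have smallest periods $\pi,\pi'\le\tau$ and share at least $2\tau-1$ positions, then $\pi=\pi'$, and this is the smallest period of their union.
\end{lemma}

\begin{proof}
The shared part has period $g=\gcd(\pi,\pi')$ and contains a full period of each interval. Both intervals then have period $g$, so $\pi=\pi'=g$. Since they share at least $g$ positions, their union has period $g$ as well.
\end{proof}

\subsection{String attractors}

Let $\cov(x)\subseteq[1,n]$ be the union of all the occurrences of a substring $x$. A set $S\subseteq[1,n]$ \emph{covers} $x$ if it intersects $\cov(x)$.

\begin{definition}[String Attractor~\cite{KP18}]
A set $S\subseteq[1,n]$ is an \emph{attractor} of $w$ if it covers every substring of $w$. The minimum size of an attractor is denoted $\gamma$.
\end{definition}

\subsection{Chains and antichains}

In a finite partial order, a \emph{chain} is a set of pairwise comparable elements, and an \emph{antichain} is a set of pairwise incomparable elements. The \emph{width} is the size of the largest antichain. Dilworth's theorem~\cite{Dil50} states that an order of width $h$ can be partitioned into $h$ chains. Such a partition can be found in polynomial time by bipartite matching~\cite{Ful56}.

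\section{Fractional Attractors and the Measure \texorpdfstring{$\gamma^*$}{gamma*}}

A \emph{weighting} $y$ assigns a nonnegative rational to each position of $w$. We write $y(I)$ for the total weight of a set $I$, and $|y|=y([1,n])$. Since we will build the attractor incrementally, we define the relaxation relative to a set $S$ of positions already chosen.

\begin{definition}[Open Substrings and Measure $\gamma^*$]\label{def:frac}
Given $S\subseteq[1,n]$, a substring is \emph{open} if $S$ does not cover it. A weighting $y$ \emph{completes} $S$ if $y(\cov(x))\ge1$ for every open $x$. The minimum of $|y|$ over the weightings that complete $\emptyset$ is denoted $\gamma^*$.
\end{definition}

This is the linear relaxation of the set cover formulation of attractors~\cite{KP18}, so $\gamma^*\le\gamma$. It has $n$ variables and $O(n^2)$ constraints, so an optimal weighting can be computed in polynomial time~\cite{Kha79}.

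\begin{observation}\label{obs:union}
The union of two overlapping open intervals is open.
\end{observation}

\begin{proof}
Every position in an occurrence of the union lies in an occurrence of one of the two parts, so it is not in $S$.
\end{proof}

We also need to know where the weight of a substring is located.

\begin{definition}[Weight in Context]
For an interval $X$, let $\Delta(X)$ be the set of shifts $d$ such that $X+d$ is an occurrence of the substring spelled by $X$. For $I\subseteq X$, we let
\[
\mu(X,I)=\sum_{d\in\Delta(X)}y(I+d)\qquad\text{and}\qquad\mu(X)=\mu(X,X).
\]
\end{definition}

The value $\mu(X,I)$ is additive in $I$. It does not change if $X$ and $I$ are moved together to another occurrence, so $\mu(x)$ is well defined for a substring $x$. It holds $\mu(x)\ge y(\cov(x))$, with equality if $x$ is isolated. A longer context has fewer occurrences, and thus
\begin{equation}\label{eq:mono}
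I\subseteq X\subseteq Y\quad\Longrightarrow\quad\mu(Y,I)\le\mu(X,I).
\end{equation}

From now on we fix $\eps=1/50$. Until the end of Section~\ref{sec:width}, we also fix a set $S$ and a weighting $y$ that completes it. In particular, $\mu(x)\ge1$ for every open $x$.

\begin{definition}[Tight Substrings]
A substring $x$ is \emph{tight} if it is open, isolated, and $\mu(x)\le1+\eps$. A tight interval $X$ is \emph{right-heavy} if $\mu(X,I)\ge1/2$, where $I$ consists of the last $\lceil|X|/2\rceil$ positions of $X$. We define \emph{left-heavy} symmetrically. The set of right-heavy tight substrings is denoted $\TT$.
\end{definition}

Every tight substring is right-heavy or left-heavy. Reversing $w$ exchanges the two cases, so it suffices to show how to cover $\TT$.

\section{Chains of Demands}\label{sec:demands}

In this section we define a partial order that resembles the suffix relation on right-extensions. We then choose a set of its elements that accounts for all of $\TT$.

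\subsection{Demands}

\begin{definition}[Demands]
A \emph{demand} is a pair $(C,P)$, where the \emph{context} $C$ is a substring of $w$ and the \emph{target} $P$ is a nonempty interval of positions of $C$. A position of $w$ \emph{meets} the demand if it lies in the target of some occurrence of $C$. We write $(C',P')\sqsubseteq(C,P)$ if $C'$ has an occurrence inside $C$ that places $P'$ inside $P$.
\end{definition}

The relation $\sqsubseteq$ is a partial order, and it shares the main property of suffix chains.

\begin{lemma}\label{le:chain}
Given a chain of demands, one can find in polynomial time a position that meets all of them.
\end{lemma}

\begin{proof}
Take any occurrence of the context of the largest demand. Going down the chain, place each context inside the previous one so that the targets are nested. Any position of the last target lies in all the targets.
\end{proof}

\begin{example}
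Take as contexts the right-extensions of $w$, each with its last position as the target. Then $\sqsubseteq$ is the suffix relation, the maximal demands are the supermaximal extensions, and the width is the size of a smallest suffixient set~\cite{COP24,FNRU25}.

Now take instead every substring as a context, with all its positions as the target. A set meets these demands if and only if it is an attractor, but the width can be too large. In a binary de Bruijn sequence of order $k$, the $2^k$ substrings of length $k$ form an antichain, although taking every $k$th position covers them all.
\end{example}

The example shows that substrings that are slight shifts of one another must be grouped before they are chained. We will group them greedily. The greedy choice works well if, wherever the substrings occur together, those further to the left are processed first.

\subsection{Ordering the substrings}

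An order on the substrings cannot in general agree with the left-to-right order at all their occurrences. The next lemma shows that it can do so locally, up to a constant number of classes.

\begin{lemma}\label{le:order}
There are an absolute constant $D_0$ and a total order $\prec$ on the isolated substrings, computable in polynomial time, with the following property. For every position $b$, the isolated intervals $X=[\alpha,c]$ such that
\begin{equation}\label{eq:near}
|X|/2\le b-\alpha+1\le2|X|
\end{equation}
can be partitioned into at most $D_0$ classes so that, within each class, $X\prec X'$ whenever $X$ starts before $X'$.
\end{lemma}

\begin{proof}
Only $O(1)$ intervals of length at most $2$ satisfy~\eqref{eq:near}. We give each its own class, and order those substrings arbitrarily. Any other isolated substring $x$ has a \emph{level} $\ell\ge0$, defined by $3\tau\le|x|<6\tau$ with $\tau=2^\ell$. The \emph{blocks} of $x$ are its substrings of length $2\tau$ at offsets $0,1,\dots,\tau$. A block is \emph{aperiodic} if its smallest period exceeds $\tau$.

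We give $x$ a type and an integer $m$. Suppose first that $x$ has aperiodic blocks. They are pairwise distinct, because their offsets differ by at most $\tau$. The lexicographically smallest is the \emph{minimizer} of $x$, and $m$ is its offset. The type of $x$ is
\begin{enumerate}
\item[1,] if $m\le\tau/2$;
\item[2,] if $m>\tau/2$.
\end{enumerate}
Otherwise, by Lemma~\ref{le:period}, the prefix of $x$ of length $3\tau$ has smallest period $\pi\le\tau$. The type of $x$ is then
\begin{enumerate}
\item[3,] if $x$ does not have period $\pi$. Here $m$ is the length of the longest prefix of $x$ with period $\pi$.
\item[4,] if $x$ has period $\pi$. Here $m\in[0,\pi)$ is the offset at which the smallest rotation of $x[1]\cdots x[\pi]$ occurs in $x$.
\end{enumerate}
The order $\prec$ sorts by decreasing level, and then by type. Next, it sorts type 1 by increasing minimizer and type 2 by decreasing minimizer. Finally, it sorts by decreasing $m$, and breaks the remaining ties arbitrarily.

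We first form the classes for a fixed level and type. By~\eqref{eq:near}, it holds $0\le b-\alpha<12\tau$. Below, $X$ and $X'$ are two intervals of the same group, starting at $\alpha<\alpha'$, and we let $j=\alpha+m$ and $j'=\alpha'+m'$.

\medskip\noindent\textbf{Types 1 and 2.}
We group by $\lfloor2(b-j)/\tau\rfloor$, which takes $O(1)$ values, so that $|j-j'|<\tau/2$. If $j'<j$, both minimizers would be blocks of both intervals, and each would be smaller than the other. If $j=j'$, the minimizers are equal and $m>m'$, so $X\prec X'$. Now let $j<j'$. In type 1 we have $j'\le\alpha+\tau$, so the minimizer of $X'$ is a block of $X$, and $X$ has the smaller minimizer. In type 2 we have $j>\alpha'$, so the minimizer of $X$ is a block of $X'$, and $X$ has the larger minimizer. In both cases $X\prec X'$.

\medskip\noindent\textbf{Types 3 and 4.}
We group by $\lfloor(b-\alpha)/\tau\rfloor$. By Lemma~\ref{le:period}, the prefixes of length $3\tau$ in a group have the same smallest period $\pi$, and lie in the same maximal interval $R$ of period $\pi$. In type 3, both $j$ and $j'$ are the position following $R$, so $m>m'$ and $X\prec X'$. In type 4 we have $\alpha'-\alpha<\pi$, since otherwise $X'-\pi$ would be another occurrence of $X'$ overlapping it. The values $j$ in a group therefore differ by less than $2\pi$. They are congruent modulo $\pi$, so there are at most two of them. We split the group by this value, and again obtain $m>m'$ and $X\prec X'$.

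\medskip
Each level now has $O(1)$ classes, which we number consecutively. We merge the classes that have the same number and the same level modulo $3$. If the level of $X$ exceeds that of $X'$ by $3$ or more, then $|X|>4|X'|$, and~\eqref{eq:near} shows that $X$ starts before $X'$. Since also $X\prec X'$, the merged classes keep the property.
\end{proof}

\subsection{Seeds, frames, and boxes}

We scan $\TT$ in the order $\prec$, skipping the substrings that have already been \emph{served}, as defined below. Each substring that is not skipped becomes a \emph{seed} $x$, and we process it as follows.

\begin{enumerate}
\item A \emph{light extension} of $x$ is an open substring that has $x$ as a prefix and in which the positions after that prefix have weight at most $2\eps$. That is, $\mu([\alpha,t],(c,t])\le2\eps$, where $[\alpha,t]$ is an occurrence of the extension and $X=[\alpha,c]$ spells $x$. Note that $x$ is a light extension of itself. We choose a longest light extension as the \emph{frame} of $x$, and let $K=[\alpha,\beta]$ be an occurrence of it.

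\item We let $q$ be the smallest position such that $\mu(K,[\alpha,q])\ge5\eps$.

\item We let $e\ge\alpha$ be the smallest position for which there is some $t\in[c,\beta]$ such that $[\alpha,t]$ is open and $\mu([\alpha,t],(e,t])\le2\eps$.

\item The seed \emph{serves} every interval $[a,b]$ that spells a member of $\TT$ and satisfies $a\in[\alpha,q]$ and $b\in[e,\beta]$. Those members of $\TT$ are now served.
\end{enumerate}

Taking $t=c$ in step 3 shows that $e\le c$, so the seed serves itself. Let $f\in[c,\beta]$ be the largest right end of an interval served by the seed. The \emph{box} of the seed is the set of pairs $[\alpha,q]\times[e,f]$.

A \emph{placement} is a seed together with an occurrence of its frame. Each placement has its own shifted copy of the positions $\alpha,q,e,c,f,\beta$, and of the box.

\begin{lemma}\label{le:frame}
Every placement satisfies the following:
\begin{enumerate}
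\item $q\le e$ and $\mu(K,[q,e])\ge1-9\eps$;
\item $\mu([a,b],(e,b])\le10\eps$ for every interval $[a,b]$ it serves;
\item its seed $X=[\alpha,c]$ satisfies~\eqref{eq:near} for every $b\in[e,f]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By step 3 and~\eqref{eq:mono}, it holds $\mu(K,(e,c])\le2\eps$. Steps 1 and 2 give $\mu(K,(c,\beta])\le2\eps$ and $\mu(K,[\alpha,q))<5\eps$. As $\mu(K)\ge1$, Claim 1 follows.

A served interval $[a,b]$ lies inside $K$ and contains $[q,e]$, so $\mu([a,b],[q,e])\ge1-9\eps$. Its total weight is at most $1+\eps$, which gives Claim 2.

Since $[a,b]$ is right-heavy and $10\eps<1/2$, its right half is not contained in $(e,b]$. That is, $a+\lfloor(b-a+1)/2\rfloor\le e$. For the seed, this gives $e-\alpha+1\ge|X|/2$. For every served interval, it gives $b\le2e-a\le2c-\alpha$, and so $f-\alpha+1\le2|X|$. This proves Claim 3.
\end{proof}

We can now define the demands. For each seed and each left end $a$ of an interval it serves, let $b(a)$ be the largest right end of an interval served by that seed and starting at $a$ or later. We create the demand with context $[a,b(a)]$ and target $[a,e]$. Let $\DD$ be the set of all these demands. If several seeds create the same demand, we attribute it to one of them. Each context thus has a fixed position inside one frame.

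\begin{lemma}\label{le:demands}
The set $\DD$ can be built in polynomial time, and it satisfies the following:
\begin{enumerate}
\item any set of positions that meets all the demands of $\DD$ covers $\TT$;
\item the demands of each seed form a chain;
\item every context $C$ is open, and $\mu(C)\le1+11\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $O(n^2)$ substrings, so every step can be done by exhaustive search. Each member of $\TT$ is spelled by a served interval $[a,b]$, and $[a,e]\subseteq[a,b]\subseteq[a,b(a)]$. This gives Claim 1. Claim 2 holds because $b(a)$ does not increase with $a$.

The context $C=[a,b(a)]$ is the union of two served intervals $[a,b']$ and $[a',b(a)]$, both of which contain $e$. It is then open by Observation~\ref{obs:union}. By~\eqref{eq:mono}, the first interval gives $\mu(C,[a,e])\le1+\eps$. By Lemma~\ref{le:frame}, the second gives $\mu(C,(e,b(a)])\le10\eps$.
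\end{proof}

\section{Bounding the Width of the Demands}\label{sec:width}

This section is devoted to the following bound, which we prove after three lemmas.

\begin{theorem}\label{thm:width}
The width of $(\DD,\sqsubseteq)$ is $O(|y|)$.
\end{theorem}

\subsection{Boxes have bounded overlap}

We first show that the greedy choice creates little redundancy, even when all the occurrences of the frames are considered. Let $D=2D_0$.

\begin{lemma}\label{le:overlap}
Every pair $(a,b)$ of positions lies in the boxes of at most $D$ placements.
\end{lemma}

\begin{proof}
The seed intervals of those placements all contain $a$. Seeds are isolated, so the placements belong to distinct seeds. By Lemma~\ref{le:frame}, the seed intervals satisfy~\eqref{eq:near}, and Lemma~\ref{le:order} splits them into $D_0$ classes. We show that no class has three members.

Otherwise, some class has two seeds $X_1=[\alpha_1,c_1]$ and $X_2=[\alpha_2,c_2]$ such that either $c_1,c_2\ge b$ or $c_1,c_2\le b$. We name them so that $X_1\prec X_2$, and then $\alpha_1\le\alpha_2\le a\le q_1$. It suffices to prove $e_1\le c_2\le\beta_1$, because then $X_2$ was served by $X_1$ and could not have become a seed.

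\medskip\noindent\textbf{Case $c_1,c_2\ge b$.}
We have $c_2\ge b\ge e_1$. Let $t\ge c_2$ be the position that defines $e_2$ in step 3, and suppose $t>\beta_1$. The interval $Z=[\alpha_1,t]$ is the union of $X_1$ and $[\alpha_2,t]$, so it is open. Since $c_1\ge b\ge e_2$, it holds
\[
\mu(Z,(c_1,t])\le\mu([\alpha_2,t],(e_2,t])\le2\eps.
\]
Then $Z$ is a light extension of $X_1$ longer than its frame, a contradiction. Hence $c_2\le t\le\beta_1$.

\medskip\noindent\textbf{Case $c_1,c_2\le b$.}
We have $c_2\le b\le\beta_1$. If $c_2\ge c_1$, then $c_2\ge e_1$ and we are done. Otherwise, consider $Z=[\alpha_1,\beta_2]$. It is the union of $X_1$ and the frame $K_2$, so it is open, and
\[
\mu(Z,(c_2,\beta_2])\le\mu(K_2,(c_2,\beta_2])\le2\eps.
\]
As $c_2<c_1\le\beta_2$, the interval $Z$ is a light extension of $X_1$, so $\beta_2\le\beta_1$. We can then take $t=\beta_2$ in step 3 for $X_1$, which gives $e_1\le c_2$.
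\end{proof}

\subsection{Counting the minimal contexts}

We fix an antichain $A\subseteq\DD$. By Lemma~\ref{le:demands}, it has at most one demand per seed. Let $\UU$ be the set of contexts of $A$ that have no other context of $A$ as a proper substring. For each string of $\UU$ we fix one demand of $A$ having it as its context, and thereby a seed and a frame.

We call the occurrences of the strings of $\UU$ \emph{minimal intervals}. None of them contains another, so they are sorted in the same way by their left ends and by their right ends. Let $h=8D+1$. A \emph{pile} is a sequence of $h$ consecutive minimal intervals $U_j=[a_j,b_j]$ that share a position, so that
\[
a_1<\dots<a_h\le b_1<\dots<b_h.
\]
Its \emph{span} is $W=[a_1,b_h]$, and its \emph{core} is $M=[a_h,b_1]$. Any minimal interval between $U_1$ and $U_h$ lies inside $W$. Therefore, every occurrence of $W$ carries a shifted copy of the pile.

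The next lemma is the main step. It says that the weight of a pile cannot be concentrated in its core.

\begin{lemma}\label{le:pile}
Every pile satisfies $\mu(W,W\setminus M)>\eps$.
\end{lemma}

\begin{proof}
Suppose that $\mu(W,W\setminus M)\le\eps$. The span $W=U_1\cup U_h$ is open, so $\mu(W,M)\ge1-\eps$.

We first find a copy of the pile around which many of the frames occur. Let $\Delta_j$ be the set of shifts $d\in\Delta(W)$ for which $U_j+d$ does not extend to an occurrence of its frame, with the context at its fixed position. By Lemma~\ref{le:frame}, the occurrences of $U_j$ that do extend contribute at least $1-9\eps$ to $\mu(U_j)$. Since $\mu(U_j)\le1+11\eps$, it follows that
\[
\sum_{d\in\Delta_j}y(M+d)\le20\eps<\frac{1-\eps}{2}\le\frac12\sum_{d\in\Delta(W)}y(M+d).
\]
Summing over $j$, we see that some $d\in\Delta(W)$ belongs to fewer than $h/2$ of the sets $\Delta_j$. We move the pile to that occurrence. More than $4D$ of its intervals now extend to placements. These placements are distinct, because each seed has at most one demand in $A$.

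Take one of them, extending $U_j$, with seed $X=[\alpha,c]$ and frame $K=[\alpha,\beta]$. Its box contains $(a_j,b_j)$. We show that it also contains one of the four pairs in $\{a_1,a_h\}\times\{b_1,b_h\}$, which contradicts Lemma~\ref{le:overlap}.

\medskip\noindent\textbf{The range $[\alpha,q]$ contains $a_1$ or $a_h$.}
Otherwise, $a_1<\alpha\le q<a_h$. The interval $Y=W\cup K$ is open, so $\mu(Y)\ge1$. Since $\beta\ge b_1$, each position of $Y$ lies in $W\setminus M$, in $(c,\beta]$, or in $[a_h,c]$. By~\eqref{eq:mono}, the first two sets have weights at most $\eps$ and $2\eps$ in $Y$. Hence $\mu(X,[a_h,c])\ge\mu(Y,[a_h,c])\ge1-3\eps$. The disjoint range $[\alpha,q]$ has weight at least $5\eps$ in $K$, and thus in $X$. Then $\mu(X)\ge1+2\eps$, which is impossible because $X$ is tight.

\medskip\noindent\textbf{The range $[e,f]$ contains $b_1$ or $b_h$.}
Otherwise, $b_1<e\le c\le f<b_h$. If $\alpha\le a_1$, then $Z=[\alpha,b_h]=X\cup W$ is open and $\mu(Z,(b_1,b_h])\le\eps$. Thus $Z$ is a light extension of $X$, and $b_h\le\beta$. Taking $t=b_h$ in step 3 gives $e\le b_1$, a contradiction. If instead $\alpha>a_1$, then $M\subseteq X\subseteq W$, so $\mu(X,M)\ge1-\eps$. As $X$ is tight, $\mu(X,(b_1,c])\le2\eps$. Taking $t=c$ in step 3 gives $e\le b_1$ again.
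\end{proof}

\begin{lemma}\label{le:minimal}
It holds $|\UU|\le2h|y|/\eps$.
\end{lemma}

\begin{proof}
Each minimal interval will charge a set of positions. Let $u\in\UU$. If some occurrence of $u$ is the last interval of a pile, we fix one such pile. In every copy of it, the last interval charges the positions of the span outside the core. Otherwise, every occurrence of $u$ charges its own positions. The occurrences of $u$ charge a total weight above $\eps$, by Lemma~\ref{le:pile} in the first case and because $\mu(u)\ge1$ in the second.

Now suppose that a minimal interval $U$ charges a position $p$. If $p$ is to the left of the core of a pile ending with $U$, then $U$ is among the first $h$ minimal intervals that start after $p$. If $p$ is to the right of the core, then $U$ is among the first $h$ that end at $p$ or later. The latter also holds if $U$ charges its own positions: the earlier minimal intervals that end at $p$ or later all contain $p$, so if there were $h-1$ of them, $U$ would end a pile. Each position is thus charged at most $2h$ times, and $\eps|\UU|\le2h|y|$.
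\end{proof}

\subsection{Counting the whole antichain}

It remains to account for the demands whose contexts are not minimal.

\begin{proof}[Proof (of Theorem~\ref{thm:width})]
Consider a demand of $A$ and any placement of its seed, in which the context is $C=[a,b(a)]$ and the target is $[a,e]$. Let $U=[i,j]$ be the first minimal interval inside $C$. We call $U$ the \emph{witness} of the placement. Let $i^-$ be the left end of the minimal interval preceding $U$, or $0$ if there is none. By the choice of $U$, it holds $i^-<a\le i$.

We claim that $j\in[e,f]$. Clearly $j\le b(a)\le f$. If $j<e$, then $U$ is shorter than $C$ and lies inside the target. The demand of $U$ would then be strictly below ours, which is impossible in an antichain.

We split $A$ into the set $A_0$ of demands for which no minimal interval starts in $[\alpha,q)$, and the set $A_1$ of the others. More precisely, we put a demand in $A_0$ if $i^-<\alpha$ and $i\ge q$. This does not depend on the placement, because a minimal interval starting in $[\alpha,i]$ lies inside the frame.

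\medskip\noindent\textbf{Demands in $A_0$.}
For every $p\in[\alpha,q]$, the witness is the first minimal interval starting at $p$ or later. Its right end $j$ is then determined by $p$, and the box contains $(p,j)$. By Lemma~\ref{le:overlap}, each position $p$ lies in the range $[\alpha,q]$ of at most $D$ of these placements. Over all the placements of one seed, those ranges have total weight $\mu(K,[\alpha,q])\ge5\eps$. Therefore,
\[
5\eps\,|A_0|\le D\,|y|.
\]

\medskip\noindent\textbf{Demands in $A_1$.}
Here $i^-\in[\alpha,q]$ or $i\in[\alpha,q]$, so the box contains $(i^-,j)$ or $(i,j)$. By Lemma~\ref{le:overlap}, each minimal interval is the witness of at most $2D$ of these placements. Each placement satisfies $[q,e]\subseteq(i^-,i)\cup U$. The sets $(i^-,i)$ of distinct minimal intervals are disjoint, and the weights $y(U)$ of all the minimal intervals add up to $\sum_{u\in\UU}\mu(u)\le2|\UU|$. Summing $y([q,e])$ over the placements and using Lemma~\ref{le:frame}, we obtain
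\[
(1-9\eps)\,|A_1|\le2D\,(|y|+2|\UU|).
\]

By Lemma~\ref{le:minimal}, it follows that $|A|=|A_0|+|A_1|=O(|y|)$.
\end{proof}

\section{Computing an Attractor of Size \texorpdfstring{$O(\gamma^*)$}{O(gamma*)}}

We now assemble the algorithm. The following lemma describes one round.

\begin{lemma}\label{le:round}
There is an absolute constant $\kappa$ such that, given a set $S$ and a weighting $y$ that completes it, one can find in polynomial time a set $S'\supseteq S$ such that $|S'|\le|S|+\kappa|y|$ and $y/(1+\eps)$ completes $S'$.
\end{lemma}

\begin{proof}
We build $\DD$ and partition it into the minimum number of chains. By Dilworth's theorem and Theorem~\ref{thm:width}, there are $O(|y|)$ chains. We choose one position per chain using Lemma~\ref{le:chain}. By Lemma~\ref{le:demands}, these positions cover the right-heavy tight substrings. The same procedure, applied to the reversals of $w$, $S$, and $y$, covers the left-heavy ones. We add all the chosen positions to $S$ to obtain $S'$.

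Let $x$ be a substring not covered by $S'$. Let $x'$ be a longest substring such that $\cov(x')\subseteq\cov(x)$. Then $x'$ is not covered by $S'$ either. It is isolated, since the union of two overlapping occurrences of $x'$ would spell a longer substring $x''$ with $\cov(x'')\subseteq\cov(x')$. As $S'$ covers all the tight substrings, it must hold $\mu(x')>1+\eps$. Hence
\[
y(\cov(x))\ge y(\cov(x'))=\mu(x')>1+\eps.\qedhere
\]
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:main})]
We start with $S=\emptyset$ and an optimal weighting, so $|y|=\gamma^*\le n$. While $|y|\ge1$, we apply Lemma~\ref{le:round} and replace $S$ by $S'$ and $y$ by $y/(1+\eps)$. This takes $O(\log n)$ rounds, and all the numbers keep polynomial bit length. At the end, $y$ completes $S$ and $|y|<1$. No substring can then be open, so $S$ is an attractor. Its size is at most
\[
\sum_{i\ge0}\frac{\kappa\,\gamma^*}{(1+\eps)^i}=51\,\kappa\,\gamma^*.
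\]
Since $\gamma^*\le\gamma\le|S|$, the theorem follows.
\end{proof}

The algorithm can also start from any given set $S$, with a minimum weighting that completes it. It then approximates, within the same constant, the least number of positions that must be added to $S$ to obtain an attractor.

\section{Conclusions and Open Questions}

We have shown that the smallest string attractor can be approximated within a constant factor in polynomial time, improving on the logarithmic ratio known since attractors were introduced. As with suffixient sets, the positions we output correspond to chains in an order on substrings. We also obtained that the polynomial-time computable measure $\gamma^*$ can replace $\gamma$ in asymptotic comparisons between measures.

Several questions remain. Our constant is far from the hardness threshold of Kempa and Prezza~\cite{KP18}, and we do not know the largest possible value of $\gamma/\gamma^*$. Our algorithm solves a linear program and enumerates all the substrings, so it is not practical on large collections. It would be useful to have a constant ratio in near-linear time. Finally, by duality, $\gamma^*$ is the value of a fractional packing of the sets $\cov(x)$. We do not know if an integral packing suffices, that is, if every string has $\Omega(\gamma)$ substrings no two of which have overlapping occurrences.

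\end{document}
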